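\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Si}{\Sigma^\infty}
\newcommand{\Oi}{\Omega^\infty}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Epi}{Epi}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}

\title{The Steinberg filtration and Kuhn's theorem for connected spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give every connected $p$-local spectrum $E$ a natural filtration whose $k$th layer is a Steinberg summand of an extended power of $\Oi E$, formed with the group $(\ZZ/p)^k$. We prove that the resulting resolution of $E$ is split exact on zeroth spaces. This extends the Whitehead conjecture from $\Sigma H\ZZ$ to all connected spectra. We deduce a Whitehead theorem for the skeleta of Segal's $\Gamma$-spaces, and a short proof of the theorem of Kuhn and Priddy.
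\end{abstract}

\maketitle

\section{Introduction and statement of results}

The Whitehead conjecture, proved by Kuhn \cite{K82} at the prime $2$ and by Kuhn and Priddy \cite{KP} at odd primes, describes an explicit split resolution of the infinite loop space $S^1$. In this paper we show that every connected infinite loop space has a resolution of the same kind.

We fix a prime $p$. \emph{All spectra, including suspension spectra, are localized at $p$.} A spectrum is connected if its homotopy groups vanish in degrees $\le 0$. Colimits, coends and Kan extensions are taken in the homotopy sense. Our notation is:
\begin{align*}
V_k &= \FF_p^k, \qquad \Aff_k = V_k \rtimes GL_k(\FF_p),\\
B_k &= \text{the poset of proper nonzero subspaces of $V_k$},\\
K^\diamond &= \text{the unreduced suspension of $K$, with $\emptyset^\diamond = S^0$},\\
QY &= \Oi \Si Y.
\end{align*}
Posets are identified with their nerves.

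Consider the filtration of $H\ZZ$ by the symmetric powers $\Sp^n(S)$ of the sphere spectrum. It jumps only at powers of $p$ \cite{Nak}, with layers
$$ L(0) = S, \qquad L(k) = \Sigma^{-k}\Sp^{p^k}(S)/\Sp^{p^{k-1}}(S). $$
Mitchell and Priddy \cite{MP} identified $\Sigma L(k)$ with the Steinberg summand of $\Si (S^1)^{\wedge V_k}_{hV_k}$. The attaching maps give a sequence
\begin{equation}\label{eq:KP}
S^1 \leftarrow \Oi \Sigma L(0) \leftarrow \Oi \Sigma L(1) \leftarrow \Oi \Sigma L(2) \leftarrow \cdots,
\end{equation}
and the theorem of Kuhn and Priddy says that it is split exact. Behrens \cite{Beh} at $p=2$, and Kuhn \cite{K15} at all primes, showed that the Goodwillie tower of $S^1$ supplies a contracting homotopy. Nervo \cite{Ner} has used this to describe the stages of that tower. The proofs in \cite{K82,KP,Beh,K15} depend on computing the homology of the spaces in (\ref{eq:KP}).

It is natural to ask what part of this is special to the circle. Whitehead's conjecture for the symmetric powers of an arbitrary space in the stable range is false, by an example of Welcher (see \cite{Mil}). On the other hand, Kuhn \cite{K84} generalized the Kahn--Priddy theorem, which is the first step of (\ref{eq:KP}), to all connected infinite loop spaces. We generalize the whole sequence.

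For a pointed space $X$, put
$$ Z_k(X) = \Big( \bigvee_{S} X^{\wedge S} \Big)_{hV_k}, $$
where $S$ runs over the subsets of $V_k$ whose affine span is $V_k$. The group $GL_k(\FF_p)$ acts on $Z_k(X)$. Define $L_0(X) = \Si X$ and
\begin{equation}\label{eq:Lk}
L_k(X) = \Sigma^{1-k} \big( B_k^\diamond \wedge \Si Z_k(X) \big)_{hGL_k(\FF_p)}, \qquad k \ge 1.
\end{equation}
This is the Steinberg summand of $\Si Z_k(X)$ (Lemma~\ref{lem:steinberg}). At $p=2$ we have $L_1(X) = \Si X^{\wedge 2}_{h\Sigma_2}$. For $X = S^1$, the term $S = V_k$ contributes $\Sigma L(k)$.

Let $E$ be a connected spectrum, and let $X = \Oi E$. We will construct a natural filtration
$$ \ast = R_{-1}(E) \to R_0(E) \to R_1(E) \to \cdots \to E $$
with colimit $E$, which we call the \emph{Steinberg filtration}. Its layers are
\begin{equation}\label{eq:layers}
R_k(E)/R_{k-1}(E) \simeq \Sigma^k L_k(X).
\end{equation}
Setting $E_k = \Sigma^{-k-1} E/R_k(E)$, so that $E_{-1} = E$, we get fiber sequences
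\begin{equation}\label{eq:fib}
E_k \xrightarrow{i_k} L_k(X) \xrightarrow{q_k} E_{k-1}.
\end{equation}
The maps $d_{-1} = q_0$ and $d_k = i_k q_{k+1}$ form a chain complex in the homotopy category:
\begin{equation}\label{eq:W}
0 \leftarrow E \xleftarrow{d_{-1}} L_0(X) \xleftarrow{d_0} L_1(X) \xleftarrow{d_1} L_2(X) \xleftarrow{d_2} \cdots.
\end{equation}

\begin{thm}\label{thm:main}
For every connected spectrum $E$ and every $k \ge 0$, the map
$$ \Oi q_k : \Oi L_k(X) \to \Oi E_{k-1} $$
has a section, natural in $E$.
\end{thm}

The familiar forms of the Whitehead conjecture follow.

\begin{cor}\label{cor:main}
Let $E$ be a connected spectrum.
\begin{enumerate}
\item The complex (\ref{eq:W}) is exact after applying $[\Si Y, -]$, for every pointed space $Y$. In particular, the homotopy spectral sequence of the Steinberg filtration collapses at $E^2$ onto the line $k=0$.
\item The map $E/R_{k-1}(E) \to E/R_k(E)$ is null after applying $\Omega^{\infty+k}$, and is zero on all homotopy groups. Hence
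$$ \ker\big(\pi_* R_k(E) \to \pi_* E\big) = \ker\big(\pi_* R_k(E) \to \pi_* R_{k+1}(E)\big). $$
\item There are natural maps $\delta_{-1}: X \to QX$ and $\delta_k : \Oi L_k(X) \to \Oi L_{k+1}(X)$ such that $d_k \delta_k + \delta_{k-1} d_{k-1}$ is homotopic to the identity for all $k \ge 0$.
\end{enumerate}
\end{cor}

For example, for any ring $\Lambda$ we obtain a natural resolution of the groups $K_n(\Lambda)_{(p)}$, $n \ge 1$, by summands of the stable homotopy groups of the classifying spaces $B(GL(\Lambda) \wr V_k)$.

There is an older generalization of the symmetric powers filtration. The spectrum $E$ is the spectrum associated to Segal's $\Gamma$-space $\mc{X}(K) = \Oi(E \wedge K)$ \cite{Seg}. Let $\sk_n \mc{X}$ be the left Kan extension of the restriction of $\mc{X}$ to pointed sets with at most $n$ non-base points, and let $F_n(E)$ be its associated spectrum. This is the filtration studied in \cite{K04}. It begins with $F_1(E) = \Si X$, and $F_n(\Sigma H\ZZ) \simeq \Sigma \Sp^n(S)$.

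\begin{thm}\label{thm:skeleta}
For every connected spectrum $E$ and every $n \ge 1$, the map
$$ E/F_n(E) \to E/F_{p^n}(E) $$
is null after applying $\Omega^{\infty+n}$, and is zero on all homotopy groups. Hence every class in $\pi_* F_n(E)$ which dies in $E$ dies in $F_{p^n}(E)$.
\end{thm}

The bound depends on neither $E$ nor the degree of the class. For the circle, Theorem~\ref{thm:main} gives back the sharp classical result.

\begin{cor}[{\cite{K82,KP}}]\label{cor:KP}
The sequence (\ref{eq:KP}) is split exact.
\end{cor}

\begin{rmk}
Two questions are left open. We do not know whether $p^n$ can be lowered to $pn$ in Theorem~\ref{thm:skeleta}. The circle shows that nothing smaller works when $n$ is a power of $p$. Also, we have not identified the maps $\delta_k$ with the attaching maps of a calculus tower, as \cite{Beh} and \cite{K15} do for the circle.
\end{rmk}

The proof of Theorem~\ref{thm:main} rests on two facts. First, when $E$ is a suspension spectrum, (\ref{eq:W}) is already split exact stably. This comes down to the existence of a nonzero fixed vector for a $p$-group acting on a nonzero $\FF_p$-vector space. Second, the terms $L_k(X)$ depend only on the space $X$, although the differentials use its infinite loop structure. They therefore preserve the exactness of the canonical resolution of $E$ by suspension spectra. A double complex combines the two facts.

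Several ideas here are borrowed. Resolutions which split on zeroth spaces were studied by Kuhn \cite{K83}. The comparison of two resolutions is a form of acyclic models \cite{BB}, and the contraction of a poset along a fixed vector is Quillen's \cite{Qui}. Tits buildings were related to partitions and symmetric powers by Arone and Dwyer \cite{AD}. Arone, Dwyer and Lesh \cite{ADL} announced another approach to the classical Whitehead conjecture, through the Bredon homology of partition complexes.

Section~\ref{sec:coends} recalls how to express $E$ as a coend over finite sets. Section~\ref{sec:filt} constructs the Steinberg filtration and treats suspension spectra. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are proved in Section~\ref{sec:proof}. Theorem~\ref{thm:skeleta} and Corollary~\ref{cor:KP} are deduced in Section~\ref{sec:skeleta}.

\section{Coends over finite sets}\label{sec:coends}

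The material in this section is known; compare \cite{K04} and \cite{Pir}.

Let $\Epi$ be the category of nonempty finite sets and surjections. By a \emph{module} we mean a functor $M$ from $\Epi^{op}$ to spectra. A functor to pointed spaces is regarded as a module by applying $\Si$. A nonunital $E_\infty$-ring $A$ determines a functor $J \mapsto A^{\wedge J}$ on $\Epi$, and we write
$$ M \otimes A = \int^{J \in \Epi} M(J) \wedge A^{\wedge J}. $$
This construction preserves colimits in $M$. The Yoneda lemma gives a natural equivalence
\begin{equation}\label{eq:yoneda}
\Epi(-,S)_+ \otimes A \simeq A^{\wedge S}.
\end{equation}

For a connected spectrum $E$ with $X = \Oi E$, let $A(E)$ be the augmentation ideal of the $E_\infty$-ring $\Si X_+$. Its underlying spectrum is $\Si X$, and this identification uses only the pointed space $X$.

\begin{lem}\label{lem:snaith}
For a connected pointed space $Y$ there is an equivalence, natural in $M$ and $Y$,
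$$ M \otimes A(\Si Y) \simeq \bigvee_{m \ge 1} \big( M(m) \wedge Y^{\wedge m} \big)_{h\Sigma_m}. $$
\end{lem}

\begin{proof}
The multiplicative Snaith splitting identifies $\Si (QY)_+$, naturally and as an augmented $E_\infty$-ring, with the free $E_\infty$-ring on $\Si Y$ \cite[\S 2.1]{K15}. Thus $A(\Si Y)$ is the free nonunital $E_\infty$-ring $\bigvee_{m\ge1} \Si Y^{\wedge m}_{h\Sigma_m}$. Distributing smash products over this wedge gives
$$ A(\Si Y)^{\wedge J} \simeq \bigvee_{m \ge 1} \Si \big( \Epi(m,J)_+ \wedge Y^{\wedge m} \big)_{h\Sigma_m}. $$
This says that $J \mapsto A(\Si Y)^{\wedge J}$ is the left Kan extension of $m \mapsto \Si Y^{\wedge m}$ from the groupoid of bijections. The coend therefore reduces to a coend over that groupoid.
\end{proof}

A finite pointed set $K$ gives a module $K^{\wedge \bullet}: J \mapsto K^{\wedge J}$.

\begin{lem}\label{lem:mccord}
There is an equivalence $\Si \Oi (E \wedge K) \simeq K^{\wedge \bullet} \otimes A(E)$, natural in $E$ and $K$.
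\end{lem}

\begin{proof}
The functor $A(-)$ preserves finite coproducts, because $\Si (X \times X')_+ \simeq \Si X_+ \wedge \Si X'_+$. So $A(E \wedge K)$ is the coproduct of copies of $A(E)$ indexed by $K \setminus \ast$. Its underlying spectrum is $\bigvee_S A(E)^{\wedge S}$, taken over the nonempty subsets $S \subseteq K \setminus \ast$.

The inclusions of the copies form a pointed map from $K$ to the space of ring maps $A(E) \to A(E \wedge K)$. Smashing these maps and multiplying gives a natural map
$$ K^{\wedge \bullet} \otimes A(E) \to A(E \wedge K). $$
Sorting functions $J \to K \setminus \ast$ by their images gives $K^{\wedge J} = \bigvee_S \Epi(J,S)_+$. By (\ref{eq:yoneda}), the map is an equivalence.
\end{proof}

Let $G$ be a functor from finite pointed sets to spectra with $G(\ast) \simeq \ast$. Extend it to finite pointed simplicial sets by realization, and put
$$ G^{st} = \colim_j \Sigma^{-j} G(S^j). $$
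The spectrum associated to a $\Gamma$-space $\mc{Y}$ is $(\Si \mc{Y})^{st}$. Let $\mathbf{1}$ be the module with $\mathbf{1}(J) = S^0$ if $|J| = 1$ and $\mathbf{1}(J) = \ast$ otherwise.

\begin{lem}\label{lem:unit}
There is a natural equivalence $\mathbf{1} \otimes A(E) \simeq E$.
\end{lem}

\begin{proof}
Apply $(-)^{st}$ to Lemma~\ref{lem:mccord}. The left side becomes $\colim_j \Sigma^{-j} \Si \Oi \Sigma^j E \simeq E$. On the right, $(-)^{st}$ commutes with the coend. It takes $K \mapsto \Si K^{\wedge J}$ to $\colim_j S^{j|J| - j}$, which is the sphere spectrum if $|J| = 1$ and is contractible otherwise.
\end{proof}

\section{The Steinberg filtration}\label{sec:filt}

For a nonempty finite set $J$, let
$$ W(J) = \{\text{functions } J \to \FF_p\}/\{\text{constants}\}. $$
Let $\mc{T}_k(J)$ be the poset of subspaces $U \subseteq W(J)$ with $1 \le \dim U \le k$. A surjection $J' \to J$ induces an injection $W(J) \to W(J')$, so $\mc{T}_k^\diamond$ is a module. We define
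$$ R_k(E) = \mc{T}_k^\diamond \otimes A(E), \qquad k \ge 0. $$

If $|J| = 1$, then $\mc{T}_k(J)$ is empty. There are therefore compatible maps $\mc{T}_k^\diamond \to \mathbf{1}$ which are the identity on singletons. If $|J| \ge 2$ and $k \ge |J| - 1$, then $\mc{T}_k(J)$ has a largest element and is contractible. It follows that $\colim_k \mc{T}_k^\diamond \simeq \mathbf{1}$, and Lemma~\ref{lem:unit} gives
$$ \colim_k R_k(E) \simeq E. $$
Since $\mc{T}_0^\diamond = \Epi(-,\mathrm{pt})_+$, we also have $R_0(E) \simeq \Si X$.

We next identify the layers. The first lemma is standard; compare \cite{AD}.

\begin{lem}\label{lem:steinberg}
The spectrum $L_k(X)$ is the summand of $\Si Z_k(X)$ cut out by the Steinberg idempotent. In particular it is connective.
\end{lem}

\begin{proof}
Let $k \ge 1$. By the Solomon--Tits theorem, $\Sigma^{1-k} \Si B_k^\diamond$ is a wedge of $0$-spheres. Its homology is the Steinberg module, which is the projective $\ZZ_{(p)}[GL_k(\FF_p)]$-module defined by the Steinberg idempotent. As a spectrum with $GL_k(\FF_p)$-action, it is therefore the corresponding retract of $\Si GL_k(\FF_p)_+$. Substitute this into (\ref{eq:Lk}).
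\end{proof}

\begin{lem}\label{lem:layers}
The equivalence (\ref{eq:layers}) holds, naturally in $E$. Here the right side is regarded as a functor of $E$ through the pointed space $X = \Oi E$.
\end{lem}

\begin{proof}
Let $k \ge 1$, and write $B(U)$ for the poset of proper nonzero subspaces of $U$. The space $\mc{T}_k(J)$ is obtained from $\mc{T}_{k-1}(J)$ by attaching a cone on $B(U)$ for each subspace $U \subseteq W(J)$ of dimension $k$. Hence
$$ \mc{T}_k(J)^\diamond / \mc{T}_{k-1}(J)^\diamond \simeq \bigvee_{\dim U = k} \Sigma B(U)^\diamond. $$

Let $\Span(J)$ be the set of functions $f: J \to V_k$ whose image has affine span $V_k$. Such an $f$ induces an injection $f^*: V_k^* \to W(J)$. Every $k$-dimensional subspace $U$ is the image of some $f^*$, and $\Aff_k$ acts freely and transitively on the set of such $f$. Taking annihilators identifies $B(V_k^*)$ equivariantly with the opposite of $B_k$. We get an equivalence of modules
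$$ \mc{T}_k^\diamond / \mc{T}_{k-1}^\diamond \simeq \big( \Sigma B_k^\diamond \wedge \Span(-)_+ \big)_{h\Aff_k}. $$

Now $\Span(J) = \coprod_S \Epi(J,S)$, where $S$ runs over the affinely spanning subsets of $V_k$. By (\ref{eq:yoneda}),
$$ R_k(E)/R_{k-1}(E) \simeq \Big( \Sigma B_k^\diamond \wedge \bigvee_S A(E)^{\wedge S} \Big)_{h\Aff_k}. $$
The group acts through bijections of the sets $S$, so this expression involves only the underlying spectrum $\Si X$ of $A(E)$. Taking orbits first by $V_k$, which acts trivially on $B_k$, gives $\Sigma^k L_k(X)$.
\end{proof}

The next lemma is the only place where the prime enters the proof of exactness.

\begin{lem}\label{lem:cone}
For $|J| \ge 2$ and $k \ge 0$, the map
$$ \Si \mc{T}_k(J)^\diamond \to \Si \mc{T}_{k+1}(J)^\diamond $$
is null as a map of $p$-local spectra with $\Sigma_J$-action.
\end{lem}

\begin{proof}
Let $P$ be a Sylow $p$-subgroup of $\Sigma_J$. Since $W(J) \ne 0$, it contains a $P$-invariant line $\ell$. The inclusions
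$$ U \subseteq U + \ell \supseteq \ell $$
give a $P$-equivariant homotopy from $\mc{T}_k(J) \to \mc{T}_{k+1}(J)$ to the constant map at $\ell$. So the map in the statement is $P$-equivariantly null. Equivalently, it is $\Sigma_J$-equivariantly null after smashing with $(\Sigma_J/P)_+$.

The composite of the transfer and the projection,
$$ \Si S^0 \to \Si (\Sigma_J/P)_+ \to \Si S^0, $$
is equivariant and has degree prime to $p$. It is therefore an equivalence. Thus our map is a retract of a null map.
\end{proof}

\begin{lem}\label{lem:free}
Let $E = \Si Y$ with $Y$ connected. For $k \ge 0$, the map $E/R_{k-1}(E) \to E/R_k(E)$ is null, naturally in $Y$. Consequently the complex (\ref{eq:W}) is split exact in the homotopy category of functors of $Y$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:snaith},
$$ R_k(E) \simeq \bigvee_{m \ge 1} \Si \big( \mc{T}_k(m)^\diamond \wedge Y^{\wedge m} \big)_{h\Sigma_m}, $$
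and $R_k(E) \to E$ is the projection to the summand $m = 1$. In particular $R_0(E) \to E$ has a natural section, which is the case $k = 0$. Moreover,
$$ E/R_k(E) \simeq \bigvee_{m \ge 2} \Sigma \Si \big( \mc{T}_k(m)^\diamond \wedge Y^{\wedge m} \big)_{h\Sigma_m}, $$
compatibly with the inclusions as $k$ varies. The other cases now follow from Lemma~\ref{lem:cone}.

These null maps are suspensions of the connecting maps of the fiber sequences (\ref{eq:fib}). So those sequences split, and (\ref{eq:W}) is obtained by splicing them.
\end{proof}

\section{Exactness on zeroth spaces}\label{sec:proof}

In this section $E$ is a variable connected spectrum and $X = \Oi E$. Brackets denote homotopy classes of natural transformations between functors of $E$. We write $\mathbb{L}_k(E) = L_k(\Oi E)$ for $k \ge 0$, and $\mathbb{L}_{-1}(E) = E$. Then (\ref{eq:W}) is a complex $\mathbb{L}_\bullet$ of functors.

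\begin{lem}\label{lem:exact}
For every functor $Z$ from connected spectra to pointed spaces, the complex $[\Si Z, \mathbb{L}_\bullet]$ is exact.
\end{lem}

\begin{proof}
The comonad $\mathsf{K} = \Si \Oi$ gives an augmented simplicial connected spectrum $\mathsf{K}^{\bullet+1} E \to E$. Applying $\Oi$ yields the augmented simplicial pointed space
\begin{equation}\label{eq:bar}
Q^{\bullet+1} X \to X.
\end{equation}
The units $Q^s X \to Q^{s+1} X$ give (\ref{eq:bar}) an extra degeneracy, natural in $E$.

Consider the groups
$$ C_{k,s} = [\Si Z, \ \mathbb{L}_k \circ \mathsf{K}^{s+1}], \qquad k, s \ge -1. $$
They form a double complex. One differential is induced by the maps $d_k$, and the other is the alternating sum of the face maps. The two commute because $d_k$ is natural for maps of spectra. We must show that $C_{\bullet,-1}$ is exact, and we do so by checking that all the other rows and columns are.

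\emph{Fix $k \ge 0$.} By Lemma~\ref{lem:layers}, the augmented simplicial spectrum $\mathbb{L}_k(\mathsf{K}^{\bullet+1}E) \to \mathbb{L}_k(E)$ is the result of applying the functor $L_k$ to (\ref{eq:bar}). Since $L_k$ is defined on all maps of pointed spaces, it carries the extra degeneracy to an extra degeneracy. Hence $C_{k,\bullet}$ is exact.

\emph{Fix $k = -1$.} By adjunction, $C_{-1,s} = [Z, Q^{s+1}X]$. This is an augmented simplicial abelian group whose underlying augmented simplicial set has an extra degeneracy. Its augmentation is therefore a weak equivalence onto the discrete group $[Z,X]$. The homotopy groups of a simplicial abelian group are the homology groups of its alternating sum complex. Hence $C_{-1,\bullet}$ is exact, even though the extra degeneracy is not additive.

\emph{Fix $s \ge 0$.} The spectrum $\mathsf{K}^{s+1}E$ is the suspension spectrum of the connected space $Q^s X$. By Lemma~\ref{lem:free}, $C_{\bullet,s}$ is exact.

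The double complex is bounded below in both directions. The first two cases show that its total complex is acyclic. The third shows that the quotient of the total complex by the subcomplex $C_{\bullet,-1}$ is acyclic. So $C_{\bullet,-1}$ is acyclic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show by induction on $k$ that
\begin{equation}\label{eq:onto}
(q_k)_* : [\Si Z, \mathbb{L}_k] \to [\Si Z, E_{k-1}]
\end{equation}
is surjective for every $Z$. For $k = 0$ this is part of Lemma~\ref{lem:exact}.

Suppose it holds for $k$. Applying it to $\Sigma Z$, and using the long exact sequence of (\ref{eq:fib}), we see that
\begin{equation}\label{eq:into}
(i_k)_* : [\Si Z, E_k] \to [\Si Z, \mathbb{L}_k]
\end{equation}
is injective. Let $x \in [\Si Z, E_k]$. Since $q_k i_k = 0$, the class $i_k x$ is a cycle. By Lemma~\ref{lem:exact} there is a class $y$ with
$$ i_k x = d_k y = i_k q_{k+1} y. $$
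Hence $x = q_{k+1} y$, which completes the induction.

Now take $Z = \Oi E_{k-1}$ in (\ref{eq:onto}). A preimage of the counit $\Si \Oi E_{k-1} \to E_{k-1}$ is adjoint to a natural section of $\Oi q_k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The sections show that (\ref{eq:fib}) induces a short exact sequence on $[\Si Y, -]$. Splicing these sequences gives (1).

Since $\Oi q_k$ has a section, the next map $\Oi E_{k-1} \to \Oi \Sigma E_k$ in the fiber sequence is null. This is the first assertion of (2). The spectrum $E/R_{k-1}(E)$ is built from the layers $\Sigma^j L_j(X)$ with $j \ge k$, so by Lemma~\ref{lem:steinberg} it has no homotopy below degree $k$. The map is therefore zero on all homotopy groups. A class in $\pi_* R_k(E)$ which dies in $E$ is the boundary of a class in $\pi_{*+1} E/R_k(E)$. That class dies in $E/R_{k+1}(E)$, and (2) follows.

For (3), let $h_k$ be the section of $\Oi q_k$. We omit $\Oi$ from the notation for maps. The self-map $1 - h_k q_k$ of $\Oi L_k(X)$ is annihilated by $q_k$, so it has the form $i_k r_k$. Then $i_k r_k i_k = i_k$, and $r_k i_k = 1$ by (\ref{eq:into}). Put $\delta_{-1} = h_0$ and $\delta_k = h_{k+1} r_k$. We find
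$$ d_k \delta_k = i_k r_k = 1 - h_k q_k, \qquad \delta_{k-1} d_{k-1} = h_k q_k, $$
and the sum is the identity.
\end{proof}

\section{Skeleta and symmetric powers}\label{sec:skeleta}

We now compare the Steinberg filtration with the filtration by skeleta. Let $\Pi_n(J)$ be the poset of partitions of $J$ with at least $2$ and at most $n$ blocks, where $\lambda \le \mu$ if $\mu$ refines $\lambda$. Pulling back partitions along surjections makes $\Pi_n^\diamond$ a module. As before, it maps to $\mathbf{1}$.

\begin{lem}\label{lem:Fn}
There are natural equivalences $F_n(E) \simeq \Pi_n^\diamond \otimes A(E)$, compatible with the maps to $E$ and with the inclusions as $n$ varies.
\end{lem}

\begin{proof}
Left Kan extension commutes with $\Si$ and with coends. By Lemma~\ref{lem:mccord}, it suffices to compute $(\Si \sk_n K^{\wedge J})^{st}$ as a functor of $J$.

First consider the functor $K \mapsto K^J$. The value of its $n$-skeleton at $K$ is the nerve of the category of factorizations $J \to L \to K$, where $L$ has at most $n$ non-base points. Fix the composite $f: J \to K$. There are no factorizations if $f$ takes more than $n$ non-base values. Otherwise, replacing $L$ by the pointed image of $J$ deforms the category of factorizations of $f$ onto a subcategory with a terminal object. So $\sk_n K^J$ is the subset of functions with at most $n$ non-base values.

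The functor $K^{\wedge J}$ is the total cofiber of the cube of functors $K^I$, $I \subseteq J$. It follows that $\sk_n K^{\wedge J}$ consists of the base point and the functions $J \to K \setminus \ast$ with at most $n$ values.

This subset is the union of the sets $K^{\wedge J/\lambda}$ over all partitions $\lambda$ with at most $n$ blocks. The union is a homotopy colimit, because for each non-base element there is a coarsest $\lambda$ whose term contains it. Applying $(\Si -)^{st}$ kills every term except that of the one-block partition, which is initial and contributes the sphere spectrum. The colimit of the resulting diagram is the cofiber of $\Si \Pi_n(J)_+ \to \Si S^0$, namely $\Si \Pi_n(J)^\diamond$.
\end{proof}

\begin{lem}\label{lem:compare}
There are natural maps over $E$,
$$ a: F_n(E) \to R_{n-1}(E), \qquad b: R_k(E) \to F_{p^k}(E), $$
compatible with the inclusions in both filtrations. The composite $ba$ is the inclusion $F_n(E) \to F_{p^{n-1}}(E)$.
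\end{lem}

\begin{proof}
For $\lambda \in \Pi_n(J)$, let $a(\lambda) \subseteq W(J)$ be the subspace of functions which are constant on the blocks of $\lambda$. Its dimension is one less than the number of blocks. For $U \in \mc{T}_k(J)$, let $b(U)$ be the partition of $J$ into the common level sets of the functions in $U$. It has at least $2$ and at most $p^k$ blocks. These are maps of posets, natural in $J$, and $ba(\lambda) = \lambda$. Now apply Lemma~\ref{lem:Fn}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:skeleta}]
By Lemma~\ref{lem:compare}, the map in question factors as
$$ E/F_n(E) \xrightarrow{a} E/R_{n-1}(E) \to E/R_n(E) \xrightarrow{b} E/F_{p^n}(E). $$
Corollary~\ref{cor:main}(2) applies to the middle map. The statement about kernels follows as in the proof of that corollary.
\end{proof}

To treat the circle, we need the identification of its skeleta mentioned in the introduction.

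\begin{lem}\label{lem:circle}
The filtration $F_n(\Sigma H\ZZ)$ is equivalent to the filtration $\Sigma \Sp^n(S)$.
\end{lem}

\begin{proof}
We may take $\mc{X}(K)$ to be the torus $(S^1)^{K \setminus \ast}$. Let $T_n(K)$ be the subspace of points with at most $n$ non-identity coordinates. The functor $T_n$ agrees with $\mc{X}$ on sets with at most $n$ non-base points, so there is a natural map $\sk_n \mc{X} \to T_n$. It is a stable equivalence: by the proof of Lemma~\ref{lem:Fn}, both sides split off $\Si \mc{X}(K)$ as the wedge of the spheres $(S^1)^{\wedge S}$ with $1 \le |S| \le n$.

Multiplication in $S^1$ gives a natural map $\Sp^n(K \wedge S^1) \to T_n(K)$. The quotient $\Sp^n(K \wedge S^1)/\Sp^{n-1}(K \wedge S^1)$ is a wedge of smash products
$$ \bigwedge_i \Sp^{n_i}(S^1)/\Sp^{n_i-1}(S^1), \qquad \sum_i n_i = n, $$
where $i$ runs over a subset of $K \setminus \ast$ and each $n_i \ge 1$. Since $S^1 \to \Sp^j(S^1)$ is an equivalence for all $j \ge 1$, a summand is contractible unless every $n_i = 1$. The remaining summands form $T_n(K)/T_{n-1}(K)$. By induction on $n$, the map is a stable equivalence. Passing to associated spectra proves the lemma.
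\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:KP}]
We use two classical facts. The spectrum $\Sigma L(k)$ is a retract of a suspension spectrum \cite{MP}. The map $\Sp^n(S) \to H\ZZ$ is injective on mod $p$ homology \cite{Nak}.

Let $E = \Sigma H\ZZ$, and put
$$ \bar{S}_k = E/\Sigma \Sp^{p^k}(S), \qquad \bar{R}_k = E/R_k(E), \qquad \bar{S}_{-1} = \bar{R}_{-1} = E. $$
Lemmas~\ref{lem:compare} and~\ref{lem:circle} give compatible maps $\beta_k: \bar{R}_k \to \bar{S}_k$ under $E$. We construct compatible maps $\alpha_k: \bar{S}_k \to \bar{R}_k$ by induction, starting from $\alpha_{-1} = 1$. There is a cofiber sequence
$$ \Sigma^k \Sigma L(k) \to \bar{S}_{k-1} \to \bar{S}_k. $$
By Corollary~\ref{cor:main}(2), any map to $\bar{R}_{k-1}$ from the $k$-fold suspension of a suspension spectrum becomes null in $\bar{R}_k$. The same holds for retracts, and so for $\Sigma^k \Sigma L(k)$. The composite $\bar{S}_{k-1} \to \bar{R}_{k-1} \to \bar{R}_k$ therefore extends to a map $\alpha_k$.

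The composite $\beta_k \alpha_k$ is a self-map of $\bar{S}_k$ under $E$. Since $E \to \bar{S}_k$ is surjective on mod $p$ homology, $\beta_k \alpha_k$ induces the identity on mod $p$ homology. As $\bar{S}_k$ is bounded below and of finite type, $\beta_k \alpha_k$ is an equivalence. It follows that $\bar{S}_{k-1} \to \bar{S}_k$ factors through $\bar{R}_{k-1} \to \bar{R}_k$, and so is null after applying $\Omega^{\infty+k}$. Hence each map
$$ \Oi \Sigma L(k) \to \Omega^{\infty+k} \bar{S}_{k-1} $$
has a section. Its fiber is $\Omega^{\infty+k+1} \bar{S}_k$, and (\ref{eq:KP}) is obtained by splicing these split fiber sequences.
\end{proof}

\end{document}
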